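\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\E}{\mathbb E}\newcommand{\M}{\mathbb M}\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\CA}{\mathcal A}\newcommand{\CB}{\mathcal B}\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}\newcommand{\CE}{\mathcal E}\newcommand{\CI}{\mathcal I}
\newcommand{\CK}{\mathcal K}\newcommand{\CL}{\mathcal L}\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}\newcommand{\CU}{\mathcal U}\newcommand{\CV}{\mathcal V}
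\newcommand{\CW}{\mathcal W}\newcommand{\CX}{\mathcal X}\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\hL}{\widehat{\mathcal L}}\newcommand{\hLa}{\widehat\Lambda}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Double recurrence for multiplicative actions]{Double recurrence for general multiplicative actions and the density regularity of $x^2-y^2=xz$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every set of integers with positive multiplicative density contains distinct $x,y,z$ with $x^2-y^2=xz$. Frantzikinakis proposed this equation as a model problem for nonlinear patterns of length three, and obtained the corresponding recurrence property for finitely generated multiplicative actions. We treat all multiplicative actions and a family of curves of unbounded degree, and we obtain an exact limit formula and the optimal lower bound for the multiple intersections. The main tool is a structural result which turns any triple correlation that is not explained by pair correlations into exact relations between translates of a single factor. We then show that these relations are incompatible with the degree of the curve.
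\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be the multiplicative group of positive rationals. A \emph{multiplicative action} $(X,\CX,\mu,T_\lambda)$ is an action of $G$ by measure preserving transformations of a Lebesgue probability space. By the correspondence principle, recurrence properties of such actions produce dilation invariant patterns in sets of positive multiplicative density \cite{Be05}. The patterns of greatest interest are the solutions of homogeneous quadratic equations in three variables.

For two of the three variables much is known \cite{FH17,FKM23,FKM24}, because correlations of two functions are governed by a spectral measure, which lives on multiplicative functions. Correlations of three functions have no such description. Frantzikinakis \cite{F25} began a systematic study of this difficulty, with the equation
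\begin{equation}\label{E:model}
x^2-y^2=xz
\end{equation}
as the guiding example. Its density regularity follows if, whenever $\mu(A)>0$, there are $m>n$ with
\begin{equation}\label{E:modelrec}
\mu\big(T_{m^2}^{-1}A\cap T_{mn}^{-1}A\cap T_{m^2-n^2}^{-1}A\big)>0.
\end{equation}
He proved \eqref{E:modelrec} for \emph{finitely generated} actions, those for which the set of transformations $T_p$, $p$ prime, is finite, and left the general case open. The actions that arise from arbitrary sets of integers need not be finitely generated, so that result does not give the density or partition regularity of \eqref{E:model}.

In this article we prove \eqref{E:modelrec} for every multiplicative action, with the optimal lower bound $\mu(A)^3-\varepsilon$. The same holds for the solutions of
\[
x^{a+b-1}z=(x+y)^a(x-y)^b,\qquad a,b\in\Z,\quad a+b\notin\{0,1\}.
\]
Some restriction on the exponents is needed. For $(a,b)=(1,0)$ we get Schur's equation $x+y=z$, and recurrence fails for the maps $\theta\mapsto n\theta$ of the circle and the set $[1/3,2/3)$. This obstruction is invisible to pair correlations, as in Ledrappier's example \cite{Le78}. The main task is to show that nothing similar can happen for our curves.

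\subsection*{Earlier work}
Recurrence along Pythagorean and related triples is known for pretentious actions \cite{FM25} and for Kronecker systems \cite{AM26}. Two-colorings contain monochromatic Pythagorean triples \cite{HKM16}, and the recent proof in \cite{L26} reduces this to pair correlations. For general actions, the closest result is that of Leng, McNamara, and Mountakis \cite{LMM26}, who proved that $x^2+y^2w^2=z^2$ is density regular. The fourth variable provides an additional average, which allows one of the three functions to be replaced by eigenfunctions. No such average is available for \eqref{E:model}. The density regular irreducible ternary quadratic equations that we know from the literature either are monomial, like $xz=y^2$, or become linear after each variable is replaced by the same power of itself.

We use an important idea from OpenAI's solution of Rokhlin's multiple mixing problem \cite{OAI26}: to form a square array of limit joinings and to saturate, in the sense of Austin \cite{Au15}, with respect to extensions in which one line of the array is treated as a parameter. Our Lemma~\ref{L:square} is an analogue of the square locality and rectangle identities of that work. Its theorems concern a mixing transformation and do not apply here, so we prove all that we need.

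\subsection*{Notation and conventions}
We write $[N]$ for the set of integers in $[1,N]$, $\E_{n\in S}$ for the average over a finite set $S$, and $T_\lambda F:=F\circ T_\lambda$. Functions are real valued, except when we use the spectral theorem. A \emph{factor} is a $G$-invariant sub-$\sigma$-algebra, taken modulo null sets, and $\CI$ is the factor of invariant sets. We write $F\perp\CY$ if $\E(F|\CY)=0$, and $\CU\perp_\CY\CV$ if $\CU$ and $\CV$ are conditionally independent over $\CY$. Unmarked norms are $L^2$ norms. We put
\[
\Phi_K:=\Big\{\prod_{p\le K}p^{a_p}\colon K<a_p\le 2K\Big\},\qquad Q_K:=\prod_{p\le K}p^{2K}.
\]
The sets $\Phi_K$ form a F\o lner sequence in $G$.

\section{Main results and applications}

Throughout, $a,b$ are integers, not both zero, and
\[
R(t):=(1+t)^a(1-t)^b,\qquad d:=a+b,\qquad q:=\gcd(a,b).
\]

\subsection{Density regularity}
A set $E\subset\N$ has \emph{positive multiplicative density} if its upper density along some multiplicative F\o lner sequence is positive. Every finite coloring of $\N$ has a color class with this property.

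\begin{theorem}\label{T:density}
Let $d\notin\{0,1\}$ and $c\in G$. Every subset of $\N$ with positive multiplicative density contains distinct $x,y,z$ such that
\[
x^{d-1}z=(x+cy)^a(x-cy)^b.
\]
In particular, this equation is partition regular.
\end{theorem}

The quadratic cases are
\[
x^2-c^2y^2=xz,\qquad (x\pm cy)^2=xz,\qquad x^2=z(x\pm cy).
\]
Examples of higher degree are $x^3=z(x^2-y^2)$ and $(x+y)^k=x^{k-1}z$ for every $k\ge3$.

\subsection{Multiple recurrence and a limit formula}
Theorem~\ref{T:density} is a consequence of the next result.

\begin{theorem}\label{T:rec}
Let $d\notin\{0,1\}$ and $c\in G$. Let $(X,\CX,\mu,T_\lambda)$ be a multiplicative action, $A\in\CX$, and $\varepsilon>0$. Then there are infinitely many rationals $t\in(0,1)$ such that
\[
\mu\big(A\cap T_{t/c}^{-1}A\cap T_{R(t)}^{-1}A\big)\ge\mu(A)^3-\varepsilon.
\]
\end{theorem}

Bernoulli actions show that $\mu(A)^3$ cannot be increased. For $a=b=c=1$ and $t=n/m$ we get \eqref{E:modelrec}.

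We obtain the lower bound by evaluating a limit. Let $\nu_{K,N}$ be the law of $Qn$, where $u\in[K,2K]$, $Q\in\Phi_K$, and then $n\in[e^{-u}N/Q]$ are chosen uniformly. Let $\E_{K,N}$ be the average over
\[
t=\frac{y_0}{Q_Km+1},\qquad y_0\sim\nu_{K,N},\quad m\in[N/Q_K],
\]
with $y_0$ and $m$ independent. The proportion of $t\ge1$ is $O(e^{-K})$, and for these values we set $R(t):=1$. Let $\CZ_q$ be the factor of functions whose spectral measure is supported on those $f$ for which $f^q$ is pretentious (see Section~\ref{S:background}). For $q=1$ this is the pretentious factor of \cite{F25}.

\begin{theorem}\label{T:limit}
Let $d\notin\{0,1\}$. For every ergodic multiplicative action and all $F_0,F_1,F_2\in L^\infty(\mu)$,
\[
\lim_{K\to\infty}\limsup_{N\to\infty}\Big|\E_{K,N}\int F_0\cdot T_tF_1\cdot T_{R(t)}F_2\,d\mu-\int F_1\,d\mu\int F_0\cdot\E(F_2|\CZ_q)\,d\mu\Big|=0.
\]
\end{theorem}

\section{Proof strategy and main ideas}

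The only number theory we use concerns pair correlations. In Section~\ref{S:closed} we define \emph{closed} factors, a variant of the Furstenberg--Zimmer theory in which pretentious functions play the role of invariant ones. Over a closed factor, the three iterates $1,t,R(t)$ are pairwise independent in the limit. We have to show that they are jointly independent.

Suppose that they are not. In Section~\ref{S:exact} we pass to a saturated extension and study, for each parameter $t$, the operator that measures how well one iterate is predicted by the other two. We show that these operators are commuting projections. A compactness argument shows that they are compatible with each other even for dependent values of $t$. The multidimensional Szemer\'edi theorem then gives a nontrivial factor $\CA$ such that each of
\[
\CA,\quad T_t\CA,\quad T_{R(t)}\CA
\]
is determined by the other two, simultaneously for the four parameters $y/(x\pm h)$ and $(y\pm h)/x$.

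To see why this is impossible, consider an algebraic model for \eqref{E:model}. Let $\phi$ be a multiplicative map into a field, and let $W(x,y):=x^2-y^2$. The relation says that $\phi(W(x,y))$ is a linear combination of $\phi(x)^2$ and $\phi(x)\phi(y)$. We have
\[
W(x+h,y)\,W(x-h,y)=W(x,y+h)\,W(x,y-h).
\]
Apply $\phi$ and put $w:=(x+h)(x-h)$. The right side lies in the span of $\phi(x)^2,\phi(x)^3,\phi(x)^4$, with coefficients that do not involve $x$. The left side is a quadratic polynomial in $\phi(y)$ with extreme coefficients $\phi(w)^2$ and $\phi(w)$. So both of these should lie in that span, and comparing degrees shows that $\phi(w/x^2)$ does not depend on $x$. This is a pair correlation, which number theory excludes. In Section~\ref{S:noexact} we carry out this argument with $\sigma$-algebras, using weak mixing of all orders to compare coefficients. In Section~\ref{S:proofs} we deal with the smallest closed factor and finish the proofs.

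\section{Background and preliminary results}\label{S:background}

\subsection{Multiplicative functions}
Let $\CM$ be the dual group of $G$, that is, the group of completely multiplicative functions of modulus one. A function $f\in\CM$ is \emph{aperiodic} if it has mean zero on every arithmetic progression, and \emph{pretentious} otherwise. The pretentious functions form a Borel subgroup of $\CM$ (see \cite[Section~4]{F25}). So do
\[
\CM_k:=\{f\colon f^k\text{ is pretentious}\},\qquad \CM_*:=\bigcup_{k\in\N}\CM_k.
\]
Each vector $\xi$ in a unitary representation of $G$ has a spectral measure $\sigma_\xi$ on $\CM$.

The first result we need combines the Gowers uniformity of aperiodic functions \cite[Theorem~2.5]{FH17} with the generalized von Neumann theorem (see \cite[Lemma~9.6]{FH17} and \cite[Proposition~7.1]{GT10}).

\begin{proposition}[\cite{FH17}]\label{P:FH}
Let $f\in\CM$ be aperiodic and $C>0$. Let $L_0,\dots,L_k$ be integer affine forms in two variables whose linear parts are pairwise independent. Then
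\[
\lim_{N\to\infty}\frac1{N^2}\sum_{v\in S\cap\Z^2}f(L_0(v))\prod_{j=1}^kb_j(L_j(v))=0,
\]
uniformly over convex sets $S\subset[-CN,CN]^2$ on which $L_0\ge1$ and over functions $b_j$ bounded by $1$.
\end{proposition}

The second is \cite[Lemma~2.5]{KMPT21}, in the form given in \cite[Proposition~4.3]{F25}.

\begin{proposition}[\cite{KMPT21}]\label{P:conc}
If $f\in\CM$ is pretentious, there are $\tau\in\R$ and a Dirichlet character $\chi$ such that
\[
\lim_{K\to\infty}\limsup_{N\to\infty}\max_{Q\in\Phi_K}\E_{n\in[N]}\big|f(Qn+1)-(Qn)^{i\tau}c_{K,N}\big|=0,
\]
where $c_{K,N}:=\exp\sum_{K<p\le N}\big(f(p)\overline{\chi(p)}p^{-i\tau}-1\big)/p$.
\end{proposition}

\subsection{An invariant mean}
Let $\Omega:=\Q^3$, with coordinates $(x,y,h)$, and put $t:=y/x$. Let $\E_{K,K',N}$ be the average over
\[
(x,y,h)=Q_0\cdot(Q_Km+1,\ y_0,\ h_0),
\]
where $Q_0\in\Phi_K$, $m\in[N/Q_K]$, $y_0\sim\nu_{K,N}$, and $h_0\sim\nu_{K',N}$ are independent. The law of $t$ is the one in Theorem~\ref{T:limit}. Fix free ultrafilters $\mathfrak u$ and $\mathfrak v_K$, $K\in\N$, and define a mean on bounded functions on $\Omega$ by
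\[
\E_\Omega:=\lim_{K\to\mathfrak u}\ \lim_{K'\to\mathfrak u}\ \lim_{N\to\mathfrak v_K}\E_{K,K',N}.
\]
The averaging over $\Phi_K$ is the ``$Q$-trick'' of \cite{FKM23}. Means that are invariant under both translations and dilations were used in \cite{BM17}.

For every $C$, the sets $\{x\le Cy\}$, $\{y\le Ch\}$, and $\{t=C\}$ have mean zero. So expressions such as $x\pm jh$, $\lambda y\pm jh$, and $R(\lambda t)$, with $j\in\Z$ and $\lambda\in G$, are positive outside a set of mean zero. We regard them as maps from $\Omega$ to $G$.

\begin{lemma}\label{L:inv}
The mean $\E_\Omega$ is invariant under the dilation of any one coordinate by $\lambda\in G$, and under the maps $\kappa_{ij}(x,y,h):=(x+ih,y+jh,h)$, $i,j\in\Z$.
\end{lemma}

\begin{proof}
The substitution $(Q,u)\mapsto(\lambda Q,u-\log\lambda)$ in the definition of $\nu_{K,N}$ does not change the range of $n$. So dilating $\nu_{K,N}$ by $\lambda$ changes it in total variation by a quantity that tends to $0$ as $K\to\infty$. This handles $y$ and $h$. The average over $Q_0$ gives invariance under simultaneous dilations, and this handles $x$. If $K'\ge2K$, then $h_0$ is divisible by $Q_K$, hence by all $Q\in\Phi_K$, and $h_0\le e^{-K'}N$. So $\kappa_{ij}$ translates $m$ and $n$ by integers that are at most $O_{i,j}(e^{2K-K'})$ times the lengths of their ranges.
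\end{proof}

\begin{lemma}\label{L:pair}
Let $U$ be a unitary representation of $G$, and let $\xi,\xi'$ be vectors.
\begin{enumerate}[(i)]
\item $\E_\Omega\langle U_t\xi,\xi'\rangle=\langle\xi_0,\xi'\rangle$, where $\xi_0$ is the projection of $\xi$ on the invariant vectors.
\item If $\sigma_\xi$ is supported on $\CM_q$, then $\E_\Omega\norm{U_{R(t)}\xi-\xi}=0$.
\item If $\sigma_\xi(\CM_q)=0$, then $\E_\Omega\langle U_\gamma\xi,\xi'\rangle=0$ when $\gamma$ is $R(t)$, $R(t)/t$, or $R(\lambda t)/R(\lambda't)$ with $\lambda\ne\lambda'$ in $G$.
\item If $\sigma_\xi(\CM_*)=0$, $k,s$ are nonzero integers, and $\gamma=(1-k^2h^2/x^2)^s$, then $\E_\Omega\langle U_\gamma\xi,\xi_{y,h}\rangle=0$ for every bounded family of vectors $\xi_{y,h}$ that does not depend on $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{L:inv}, the weak mean of $U_t\xi$ is invariant, and (i) follows. For the other parts, the spectral theorem and Fatou's lemma reduce matters to iterated upper limits for a single $f\in\CM$. We may take $Q_0=1$, and we may discard the region where one of the forms below is not positive, since its proportion tends to $0$.

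For (ii), it suffices to show that $|f(x\pm y)-f(x)|$ has mean tending to $0$ when $f$ is pretentious, and to apply this to $q$-th powers. We have $x=Q_Km+1$ and $x\pm y=Qn'+1$, where $n':=(Q_K/Q)m\pm n$. For large $N$, the law of $n'$ is at most three times the uniform law on $[2N/Q]$. Apply Proposition~\ref{P:conc} to both numbers. The constants $c_{K,N/Q_K}$ and $c_{K,2N/Q}$ differ by $o(1)$ as $N\to\infty$, and the ratio $Qn'/(Q_Km)$ tends to $1$ in probability as $N$ and then $K$ tend to infinity. This proves (ii).

For (iii), let $f\notin\CM_q$. Then $f^a$ or $f^b$ is aperiodic. Fix $K,Q,u$. Each $f(\gamma)$ is a product of powers of $f$ evaluated at affine forms in $(m,n)$ with pairwise independent linear parts, and one of these powers is aperiodic. So Proposition~\ref{P:FH} applies.

For (iv), we average first over $m$, which is independent of $(y,h)$. By the Cauchy--Schwarz inequality it suffices to show that
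\[
\E_h\big|\E_m\,f^s(x+kh)\,f^s(x-kh)\,f^{-2s}(x)\big|\to0\qquad\text{for }f\notin\CM_*.
\]
The absolute value can be replaced by a bounded function of $h$. We then apply Proposition~\ref{P:FH} to the forms $x+kh$, $x-kh$, $x$, $h$.
\end{proof}

By (ii) and (iii), the functions with spectral measure supported on $\CM_q$ are those with $\E_\Omega\norm{T_{R(t)}F-F}=0$. So they form the $L^2$ space of a factor $\CZ_q$. Combining (i)--(iii), we also get for every action that
\begin{equation}\label{E:ergpair}
\E_\Omega\int F\cdot T_tF'=\E_\Omega\int T_{R(t)}F\cdot T_tF'=\int\E(F|\CI)\,\E(F'|\CI).
\end{equation}

Define a mean on $G$ by $\M_\lambda\,\varphi(\lambda):=\lim_{k\to\mathfrak u}\E_\Omega\,\varphi((1+t)^{k!})$. It vanishes on finite sets. Let $\xi_*$ be the spectral projection of $\xi$ corresponding to $\CM_*$. Lemma~\ref{L:pair}, applied with $(a,b)=(k!,0)$, gives
\begin{equation}\label{E:M}
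\M_\lambda\norm{U_\lambda\xi_*-\xi_*}=0,\qquad \M_\lambda\langle U_\lambda\xi,\xi'\rangle=\langle\xi_*,\xi'\rangle.
\end{equation}
Hence, for every action, the functions with spectral measure supported on $\CM_*$ form the $L^2$ space of a factor. We denote it by $\CZ(X)$.

\subsection{The extension by fields}
From now on a \emph{system} is a probability algebra with a measure preserving action of $G$. It need not be separable.

Given a system $X$, a \emph{field} is a bounded map $\Phi\colon\Omega\to L^\infty(X)$. Fields form a commutative algebra with the invariant state $\int\Phi:=\E_\Omega\int\Phi_\omega\,d\mu$. Its completion is a system $X^*$, which contains $X$ as the constant fields. We will use the following immediate facts.
\begin{itemize}
\item For a factor $\CY$ of $X$, the fields with values in $L^\infty(\CY)$ generate a factor $\CY^*$ of $X^*$, and conditional expectation on $\CY^*$ is computed pointwise in $\omega$. In particular $\CX\perp_\CY\CY^*$, and $\CU\perp_\CY\CV$ implies $\CU^*\perp_{\CY^*}\CV^*$.
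\item Each map $\gamma\colon\Omega\to G$ defines an automorphism $T_\gamma$ of $X^*$ by $(T_\gamma\Phi)_\omega:=T_{\gamma(\omega)}\Phi_\omega$. These automorphisms commute with each other and with $G$, preserve each $\CY^*$, and act trivially on $\CI^*$.
\item Each symmetry $\kappa$ in Lemma~\ref{L:inv} defines an automorphism by $(\kappa\Phi)_\omega:=\Phi_{\kappa\omega}$. It acts trivially on $\CX$, preserves each $\CY^*$, and satisfies $\kappa T_\gamma=T_{\gamma\circ\kappa}\kappa$.
\end{itemize}

\section{Closed factors}\label{S:closed}

The material of this section adapts the structure theory of \cite{Fu77,Zi76} to the mean $\M$.

\subsection{The hull of a factor}

\begin{definition}
Let $\CY$ be a factor of $X$. A bounded function $F$ is \emph{mixing over $\CY$} if
\[
\M_\lambda\norm{\E(F\cdot T_\lambda F|\CY)}^2=0.
\]
By \eqref{E:M}, this means that the spectral measure of $F\otimes F$ on $X\times_\CY X$ gives no mass to $\CM_*$.
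\end{definition}

This property does not depend on the ambient system, and it persists when $\CY$ is made smaller.

\begin{lemma}\label{L:plus}
There is a factor $\CY^+\supset\CY$ such that a bounded $F$ is mixing over $\CY$ if and only if $F\perp\CY^+$. If $\CU\supset\CY$ is a factor and $\CY^+_\CU$ denotes the same object formed in $\CU$, then $\CY_\CU^+\subset\CY^+$, and $\E(\cdot|\CU)$ maps $L^2(\CY^+)$ into $L^2(\CY^+_\CU)$.
\end{lemma}

\begin{proof}
Consider all functions $\E(H\cdot(1\otimes F')|\CX)$, where $X'$ is an extension of $\CY$, $F'\in L^\infty(X')$, and $H$ is bounded and $\CZ(X\times_\CY X')$-measurable. This collection is invariant and contains $L^\infty(\CY)$. It is closed under products, as we see by using the extension $X_1'\times_\CY X_2'$. So its closed span is the $L^2$ space of a factor $\CY^+$.

If $F\perp\CY^+$, we take $X'=X$ and $F'=F$ and find that $F$ is mixing. Conversely, if $F$ is mixing, then \eqref{E:M} and the Cauchy--Schwarz inequality give
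\begin{equation}\label{E:tensor}
\norm{\E(F\otimes F'|\CZ(X\times_\CY X'))}^2=\M_\lambda\int\E(F\cdot T_\lambda F|\CY)\,\E(F'\cdot T_\lambda F'|\CY)=0,
\end{equation}
so $F\perp\CY^+$. The inclusion $\CY^+_\CU\subset\CY^+$ is clear from the construction. The last assertion holds because a bounded $\CU$-measurable function orthogonal to $\CY^+_\CU$ is mixing, hence orthogonal to $\CY^+$.
\end{proof}

We call $\CY$ \emph{closed} if $\CY^+=\CY$, that is, if every bounded $F\perp\CY$ is mixing over $\CY$. A closed factor contains $\CZ(X)$, hence $\CI$. The operation $\CY\mapsto\CY^+$ is monotone. Iterating it transfinitely, we reach the smallest closed factor $\overline\CY$ containing $\CY$, the \emph{hull} of $\CY$. Taking hulls commutes with all automorphisms of the system.

\begin{lemma}\label{L:hull}
Let $\CY\subset\CU\cap\CV$ be factors with $\CU\perp_\CY\CV$.
\begin{enumerate}[(i)]
\item If $\CY$ is closed in $\CU$, then $\CU\perp_\CY\overline\CV$.
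\item In all cases $\overline\CU\cap\overline\CV=\overline\CY$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F\in L^\infty(\CU)$ with $F\perp\CY$. Since $\E(F\cdot T_\lambda F|\CV)=\E(F\cdot T_\lambda F|\CY)$, the function $F$ is mixing over $\CV$ in the situation of (i). So $\CU\perp_\CY\CV^+$, and (i) follows by transfinite induction.

For (ii), let $\CY'\subset\overline\CY$ be the hull of $\CY$ in $\CU$. Then $\CU\perp_{\CY'}(\CV\vee\CY')$, so $\CU\perp_{\CY'}\overline\CV$ by (i). Hence $(\CU\vee\overline\CY)\perp_{\overline\CY}\overline\CV$. As $\overline\CY$ is closed in $\overline\CV$, a second application of (i) gives $\overline\CU\perp_{\overline\CY}\overline\CV$.
\end{proof}

\subsection{Two independence results}
Put $r_0:=1$, $r_1:=t$, and $r_2:=R(t)$. For a given factor $\CL$ of $X$ we write
\[
\CX^\circ:=\CL^*\vee\CX.
\]

\begin{lemma}\label{L:pairwise}
Let $\CL$ be closed in $X$. Then $\CL^*$ is closed in $\CX^\circ$, and the three factors $T_{r_j}\CX^\circ$ are pairwise independent over $\CL^*$.
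\end{lemma}

\begin{proof}
The functions $cF$, with $c\in L^\infty(\CL^*)$, $F\in L^\infty(X)$, and $F\perp\CL$, span the orthocomplement of $L^2(\CL^*)$ in $L^2(\CX^\circ)$. They are mixing over $\CL^*$, which proves the first claim. For such an $F$, for $F'\in L^\infty(X)$, and for $\gamma\in\{t,R(t),R(t)/t\}$, we compute on $X\times_\CL X$ that
\[
\norm{\E(T_\gamma F\cdot F'|\CL^*)}^2=\E_\Omega\langle T_\gamma(F\otimes F),F'\otimes F'\rangle.
\]
This is $0$ by parts (i) and (iii) of Lemma~\ref{L:pair}.
\end{proof}

The next lemma is our substitute for comparing the coefficients of polynomials.

\begin{lemma}\label{L:powers}
Let $v$ be one of the coordinates $x,y$, and let $\delta_\lambda$ be the automorphism of $X^*$ induced by $v\mapsto\lambda v$. Let $\CW$ be generated by factors $T_\gamma\CX$, where the maps $\gamma$ do not depend on $v$. Let $\CB$ be a closed factor of $X^*$ that is preserved by $T_v^{\pm1}$ and by all $\delta_\lambda$. Then the factors $T_v^j\CW$, $j\in\Z$, are independent over $\CB$.
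\end{lemma}

\begin{proof}
We first recall Furstenberg's theorem on weakly mixing extensions \cite{Fu77} in the form we need. Let $\CB$ be closed in some system, and let $\Psi_j$ be finitely many bounded functions indexed by distinct integers, with $\Psi_{j_0}\perp\CB$ for some $j_0$. Then
\begin{equation}\label{E:wm}
\lim_{K\to\infty}\E_{\lambda\in\Phi_K}\Big\lVert\E\Big(\prod_jT_\lambda^j\Psi_j\Big|\CB\Big)\Big\rVert^2=0.
\end{equation}
Indeed, $\CB$ is also closed in the relative square. So it suffices to prove that the averages of $\int\prod_jT_\lambda^j\Psi_j$ tend to $0$, which we do by induction on the number of terms. Translate the indices so that an index other than $j_0$ is $0$, and remove that term by van der Corput's inequality. The induction hypothesis then leaves averages over $\lambda'$ of $\norm{\E(\Psi_{j_0}\cdot T_{\lambda'}^k\Psi_{j_0}|\CB)}$, for some $k\ne0$. These tend to $0$ by the mean ergodic theorem, because $f^k=1$ implies $f\in\CM_*$.

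Now let $\Psi_j$ be bounded functions that are fixed by all $\delta_\lambda$, one of them orthogonal to $\CB$. Applying $\delta_\lambda$ gives
\[
\Big\lVert\E\Big(\prod_jT_v^j\Psi_j\Big|\CB\Big)\Big\rVert=\Big\lVert\E\Big(\prod_jT_\lambda^jT_v^j\Psi_j\Big|\CB\Big)\Big\rVert\qquad\text{for every }\lambda\in G,
\]
so the left side is $0$ by \eqref{E:wm}. If $\Psi\in L^\infty(\CW)$, then both $\E(\Psi|\CB)$ and $\Psi-\E(\Psi|\CB)$ are fixed by all $\delta_\lambda$. The lemma follows by multilinearity.
\end{proof}

\section{Triple correlations and exact relations}\label{S:exact}

A \emph{pair} $(X,\CL)$ consists of a separable system and a factor. It is \emph{closed} if $\CL$ is closed. For $\Psi_j\in L^\infty(X^*)$ let
\[
\Lambda(\Psi_0,\Psi_1,\Psi_2):=\E\big(T_{r_0}\Psi_0\cdot T_{r_1}\Psi_1\cdot T_{r_2}\Psi_2\,\big|\,\CL^*\big).
\]
Our goal is the following result, which does not use the assumption on $d$.

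\begin{theorem}\label{T:exact}
Suppose that for some closed pair we have $\Lambda(F_0,F_1,F_2)\ne0$, where $F_j\in L^\infty(X)$ and $F_0\perp\CL$, $F_1\perp\CL$, $F_2\perp\CL$. Then there are a closed pair $(X,\CL)$, a number $k\in\N$, and a factor $\CA$ with
\[
\CL^*\subsetneq\CA\subset\CL^*\vee\CX,
\]
with the following property. For each of the four maps $t'=y/(x\pm kh)$ and $t'=(y\pm kh)/x$, each of the factors $\CA$, $T_{t'}\CA$, $T_{R(t')}\CA$ is contained in the join of the other two.
\end{theorem}

\subsection{Saturation}
For $i\in\{0,1,2\}$ and $\Psi\in L^2(\CX^\circ)$ put
\[
\CO_i:=\bigvee_{j\ne i}T_{r_j/r_i}\CX^\circ,\qquad D_i\Psi:=\E(\Psi|\CO_i),\qquad P_i\Psi:=\E(D_i\Psi|\CX^\circ).
\]
The operator $P_i$ on $L^2(\CX^\circ)$ is self-adjoint and $L^\infty(\CL^*)$-linear. It commutes with $G$, and it contracts the $L^2$ and $L^\infty$ norms. Moreover $\langle P_i\Psi,\Psi\rangle=\norm{D_i\Psi}^2$. Hence:
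\begin{equation}\label{E:kernel}
\begin{gathered}
P_i\Psi=\Psi\ \text{ if and only if $\Psi$ is $\CO_i$-measurable};\\
P_i\Psi=0\ \text{ if and only if $\Lambda$ vanishes with $\Psi$ in slot $i$ and any elements of $L^\infty(\CX^\circ)$ in the others}.
\end{gathered}
\end{equation}

A pair $(X',\CL')$ \emph{extends} $(X,\CL)$ if $X$ is a factor of $X'$, $\CL\subset\CL'$, and $\CX\perp_\CL\CL'$. This relation is transitive. It preserves the hypothesis on $F_0,F_1,F_2$ in Theorem~\ref{T:exact}, and it enlarges $\CO_i$. We call a pair \emph{saturated} if for every extension, every $i$, and every $F\in L^2(X)$, the function $D_iF$ is the same in the extension as in the original pair.

\begin{lemma}\label{L:sat}
Every closed pair has a closed saturated extension.
\end{lemma}

\begin{proof}
Given a closed pair, an index $i$, and a function $F$, choose an extension $(X',\CL')$ for which $\norm{D_iF}$ is within $\varepsilon$ of its supremum over all extensions. Replace $\CL'$ by its hull in $X'$. By Lemma~\ref{L:hull}(i) we still have an extension, and the norm has not decreased.

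Repeat this to get a sequence of closed pairs $(X_n,\CL_n)$ with $\varepsilon\to0$. We arrange that every $i$, and every member of a countable dense subset of every $L^2(X_n)$, is treated infinitely often. The inverse limit $(X_\infty,\CL_\infty)$ extends all these pairs. It is closed, since for $F\in L^\infty(X_n)$ the function $F-\E(F|\CL_n)$ is mixing over $\CL_\infty$. An extension of the limit extends every stage, so it cannot increase $\norm{D_iF}$ for a dense set of $F$, hence for any $F$. Since the $\sigma$-algebras are nested, equality of the norms gives equality of the functions.
\end{proof}

For the rest of this section, $(X,\CL)$ is a closed saturated pair that satisfies the hypothesis of Theorem~\ref{T:exact}.

\subsection{The square}
Let $\pi_j\colon L^\infty(X)\to L^\infty(X^*)$ be the restriction of $T_{r_j}$. Let $\hL\subset\CL^*$ be the separable factor generated by the functions $\Lambda(F_0,F_1,F_2)$, $F_j\in L^\infty(X)$. It contains each $\pi_j\CL$. Let $Y$ be the separable system
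\[
\CY:=\hL\vee\pi_0\CX\vee\pi_1\CX\vee\pi_2\CX.
\]
Lemma~\ref{L:pairwise} gives
\begin{equation}\label{E:Yind}
\pi_j\CX\perp_{\pi_j\CL}(\hL\vee\pi_l\CX)\qquad\text{for }j\ne l.
\end{equation}

We now form $Y^*$, which introduces a second copy of the parameter. Acting pointwise, each $\pi_j$ extends to an embedding of $X^*$ in $Y^*$ that commutes with all $T_\gamma$ and all symmetries. For $\Psi_j\in L^\infty(X^*)$ let
\[
\hLa(\Psi_0,\Psi_1,\Psi_2):=\E\big(\pi_0\Psi_0\cdot\pi_1\Psi_1\cdot\pi_2\Psi_2\,\big|\,\hL^*\big).
\]
Thus $\hLa$ is obtained by applying $\Lambda$ to the values of the fields at each $\omega$.

\begin{lemma}\label{L:square}
Let $P=P_i$ for some $i$. For all $\Psi_j\in L^\infty(\CX^\circ)$,
\begin{equation}\label{E:square}
\hLa(P\Psi_0,\Psi_1,\Psi_2)=\hLa(\Psi_0,P\Psi_1,\Psi_2)=\hLa(\Psi_0,\Psi_1,P\Psi_2)=\hLa(\Psi_0,P\Psi_1,P\Psi_2).
\end{equation}
\end{lemma}

\begin{proof}
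By $L^\infty(\CL^*)$-linearity and approximation, one slot at a time, we may assume that $\Psi_j=F_j\in L^\infty(X)$. Write $D:=D_i$ and
\[
\CO:=\hL^*\vee\bigvee_{j\ne i}T_{r_j/r_i}\CY.
\]
Let $j\ne l$. By \eqref{E:Yind}, the pair $(Y,\hL\vee\pi_l\CX)$ extends $(X,\CL)$ through $\pi_j$. Saturation therefore gives
\[
\E\big(\pi_jF_j\,\big|\,(\hL\vee\pi_l\CX)^*\vee\CO\big)=\pi_jDF_j.
\]
The right side is $\CO$-measurable, and $\pi_lF_l$ is measurable with respect to the $\sigma$-algebra on the left. Hence
\[
\E(\pi_jF_j|\CO)=\pi_jDF_j,\qquad \E(\pi_jF_j\cdot\pi_lF_l|\CO)=\pi_jDF_j\cdot\pi_lDF_l.
\]
Conditioning on $\CO$, we deduce that the four functions
\begin{equation}\label{E:four}
\hLa(DF_0,F_1,F_2),\quad\hLa(F_0,DF_1,F_2),\quad\hLa(F_0,F_1,DF_2),\quad\hLa(F_0,DF_1,DF_2)
\end{equation}
are all equal to $\hLa(DF_0,DF_1,DF_2)$.

Next we claim that if one argument of $\hLa$ lies in $L^\infty(X)$, then the other two may be replaced by their conditional expectations on $\CX^\circ$. By symmetry consider $\hLa(F_0,\Psi_1,\Psi_2)$. We may replace $\pi_0F_0$ by its conditional expectation on $(\hL\vee\pi_1\CX\vee\pi_2\CX)^*$. This is computed pointwise, so it is an $L^2$ limit of sums of functions $\psi\cdot\pi_1F\cdot\pi_2F'$, with $\psi\in L^\infty(\hL)$ and $F,F'\in L^\infty(X)$. By \eqref{E:Yind},
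\[
\E\big(\psi\cdot\pi_1(F\Psi_1)\cdot\pi_2(F'\Psi_2)\,\big|\,\hL^*\big)=\psi\cdot\pi_1\E(F\Psi_1|\CL^*)\cdot\pi_2\E(F'\Psi_2|\CL^*).
\]
This depends only on $\E(\Psi_1|\CX^\circ)$ and $\E(\Psi_2|\CX^\circ)$, which proves the claim. Applying it to \eqref{E:four} gives \eqref{E:square}.
\end{proof}

\subsection{Commuting projections}
Let $\mathfrak P$ be the set of operators $\kappa P_i\kappa^{-1}$, where $i\in\{0,1,2\}$ and $\kappa$ is one of the translations $\kappa_{jl}$. These are the operators $P_i$ formed with $t\circ\kappa$ in place of $t$. Since the symmetries commute with $\hLa$, identity \eqref{E:square} holds for every $P\in\mathfrak P$.

Let $\{j,l,m\}=\{0,1,2\}$, $\psi\in L^\infty(\hL)$, and $F_l,F_m\in L^\infty(X)$. We call
\begin{equation}\label{E:dual}
F^\sharp:=\pi_j^{-1}\E(\psi\cdot\pi_lF_l\cdot\pi_mF_m\,|\,\pi_j\CX)\in L^\infty(X)
\end{equation}
a \emph{dual function}. For $\Psi\in L^\infty(X^*)$, the inner product $\langle F^\sharp,\Psi\rangle$ is the integral of $\psi$ against $\hLa$, with $\Psi,F_l,F_m$ in slots $j,l,m$. Let $\CE\subset L^2(X)$ be the closed span of the dual functions. It is an $L^\infty(\CL)$-module. If $F\in L^2(X)$ is orthogonal to $\CE$, then $\Lambda$ vanishes when $F$ is put in any slot. By \eqref{E:kernel},
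\begin{equation}\label{E:Eperp}
PF=0\qquad\text{for all }P\in\mathfrak P\text{ and }F\in L^2(X)\ominus\CE.
\end{equation}

\begin{lemma}\label{L:proj}
The operators in $\mathfrak P$ are commuting orthogonal projections.
\end{lemma}

\begin{proof}
Let $\CE^\circ$ be the closed span of $L^\infty(\CL^*)\cdot\CE$. Its orthocomplement in $L^2(\CX^\circ)$ is the closed span of $L^\infty(\CL^*)\cdot(L^2(X)\ominus\CE)$. By \eqref{E:Eperp} and self-adjointness, every $P\in\mathfrak P$ has range in $\CE^\circ$. On the other hand, if $\hLa$ vanishes whenever $\Psi$ is put in one of its slots and elements of $L^\infty(X)$ in the others, then $\Psi$ is orthogonal to $\CE^\circ$.

So it suffices to show that $P^2$ and $P$, and also $PP'$ and $P'P$, have the same effect in each slot of $\hLa$. By \eqref{E:square}, an operator may be moved from any slot to any other, so we only check slot $0$. We have
\begin{align*}
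\hLa(P^2\Psi_0,\Psi_1,\Psi_2)&=\hLa(\Psi_0,P\Psi_1,P\Psi_2)=\hLa(P\Psi_0,\Psi_1,\Psi_2),\\
\hLa(PP'\Psi_0,\Psi_1,\Psi_2)&=\hLa(\Psi_0,P\Psi_1,P'\Psi_2)=\hLa(P'P\Psi_0,\Psi_1,\Psi_2).\qedhere
\end{align*}
\end{proof}

The second computation is the classical proof that the centroid of a multilinear map is commutative.

In \eqref{E:square}, the operator and the form use two different copies of the parameter. We need the identity when both use the same copy. The key is to show that $PF$ depends on the parameter only through coefficients that are fixed by every $T_\gamma$. This is where we use \eqref{E:ergpair}.

\begin{lemma}\label{L:tight}
If $P\in\mathfrak P$ and $F\in L^2(X)$, then $PF\in L^2(\CI^*\vee\CX)$.
\end{lemma}

\begin{proof}
By \eqref{E:Eperp}, we may assume that $F$ is the dual function \eqref{E:dual}. After exchanging $l$ and $m$ if necessary, we have $1\in\{j,l\}$. Then \eqref{E:ergpair} shows that $\pi_j\CX$ and $\pi_l\CX$ are independent over $\CI$.

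Write $F^\sharp=\mathsf KF_l$, keeping $\psi$ and $F_m$ fixed. In \eqref{E:dual} we may replace $\psi\cdot\pi_mF_m$ by its conditional expectation on $\pi_j\CX\vee\pi_l\CX$. We approximate the latter in $L^2$ by a finite sum $\sum_n\pi_j\varphi_n\cdot\pi_l\varphi_n'$ of bounded functions. Then $\mathsf KF'$ is approximated in $L^2$ by
\[
\sum_n\varphi_n\cdot\E(\varphi_n'F'|\CI),
\]
uniformly for $\norm{F'}_\infty\le1$. Hence $\mathsf K$, applied pointwise in $\omega$, maps $L^\infty(X^*)$ into $L^2(\CI^*\vee\CX)$.

For $\Psi\in L^\infty(\CX^\circ)$, we use \eqref{E:square} to move $P$ from slot $j$ to slot $l$, and get
\[
\langle PF^\sharp,\Psi\rangle=\langle F^\sharp,P\Psi\rangle=\langle\mathsf KPF_l,\Psi\rangle.
\]
Since $\CI\subset\CL$, it follows that $PF^\sharp=\mathsf KPF_l\in L^2(\CI^*\vee\CX)$.
\end{proof}

For a translation $\kappa$, let $\Lambda^\kappa$ be the form $\Lambda$ with $t\circ\kappa$ in place of $t$.

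\begin{lemma}\label{L:same}
For every $P\in\mathfrak P$, every translation $\kappa$, and all $\Psi_j\in L^\infty(\CX^\circ)$,
\[
\Lambda^\kappa(P\Psi_0,\Psi_1,\Psi_2)=\Lambda^\kappa(\Psi_0,P\Psi_1,\Psi_2)=\Lambda^\kappa(\Psi_0,\Psi_1,P\Psi_2).
\]
\end{lemma}

\begin{proof}
We prove the first identity; the second is proved in the same way. As before, we may assume that $\Psi_j=F_j\in L^\infty(X)$. Consider the bounded $L^\infty(\CI)$-linear operator
\[
B\colon L^2(X)^2\to L^2(\hL),\qquad B(F,F'):=\Lambda(F,F_1,F_2)-\Lambda(F_0,F',F_2).
\]
By \eqref{E:square}, the pointwise extension of $B$ to fields annihilates $\Theta:=(PF_0,PF_1)$. So $\Theta$ is orthogonal to $c\,B^*\psi$ for all $c\in L^\infty(\CI^*)$ and $\psi\in L^2(\hL)$. The space $L^2(\CI^*\vee\CX)^2$ is the orthogonal sum of the closed span of these elements and the closed span of $L^\infty(\CI^*)\cdot\ker B$. It contains $\Theta$ by Lemma~\ref{L:tight}. Hence $\Theta$ is a limit of sums of elements $(cF,cF')$ with $c\in L^\infty(\CI^*)$ and $B(F,F')=0$.

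Since every $T_\gamma$ fixes $c$, for such elements we have
\[
\Lambda^\kappa(cF,F_1,F_2)-\Lambda^\kappa(F_0,cF',F_2)=c\cdot\kappa B(F,F')=0.
\]
The left side is an $L^2$-continuous function of $(cF,cF')$, so it also vanishes for $\Theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:exact}}
By \eqref{E:kernel} and Lemma~\ref{L:proj}, $P_i$ is the conditional expectation on $\CX^\circ\cap\CO_i$, and $\Lambda$ does not change when $P_i$ is applied in slot $i$. By Lemma~\ref{L:same}, it does not change when $P_i$ is applied in any slot $j$. Hence $P_j(1-P_i)=0$ for all $i,j$, and so $P_0=P_1=P_2=:P$.

Put $P^{jl}:=\kappa_{jl}P\kappa_{jl}^{-1}$. By hypothesis there is $F\in L^\infty(X)$ with $F\perp\CL$, $\norm F=1$, and $\eta:=\langle PF,F\rangle>0$. As $F$ is fixed by the symmetries, $\langle P^{jl}F,F\rangle=\eta$ for all $j,l$. The projections $P^{jl}$, $(j,l)\in[M]^2$, commute. So their joint spectral measure at $F$ is the law of a random subset of $[M]^2$ with expected density $\eta$.

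If $M$ is large enough, the multidimensional Szemer\'edi theorem \cite{FK78} shows that every subset of $[M]^2$ with density at least $\eta$ contains four points $(j\pm k,l)$, $(j,l\pm k)$ with $k\in\N$. So for some $j,l,k$ the product of the four corresponding projections does not annihilate $F$. Conjugating by $\kappa_{jl}$, we may assume that $j=l=0$. Then
\[
P_*:=P^{k,0}P^{-k,0}P^{0,k}P^{0,-k}
\]
is the conditional expectation on a factor $\CA$ with $\CL^*\subset\CA\subset\CX^\circ$. We have $\CA\ne\CL^*$, because $P_*F\ne0$ and $F\perp\CL^*$.

Fix one of the four translations $\kappa$, and write $r_j'=r_j\circ\kappa$. Let $\Psi\in L^\infty(\CA)$. Then $T_{r_0'}\Psi$ is measurable with respect to $T_{r_1'}\CX^\circ\vee T_{r_2'}\CX^\circ$. By Lemma~\ref{L:same},
\[
\Lambda^\kappa(\Psi,\Psi_1,\Psi_2)=\Lambda^\kappa(P_*^2\Psi,\Psi_1,\Psi_2)=\Lambda^\kappa(\Psi,P_*\Psi_1,P_*\Psi_2).
\]
By pairwise independence over $\CL^*$, the function $T_{r_1'}P_*\Psi_1\cdot T_{r_2'}P_*\Psi_2$ is the conditional expectation of $T_{r_1'}\Psi_1\cdot T_{r_2'}\Psi_2$ on $T_{r_1'}\CA\vee T_{r_2'}\CA$. Therefore $T_{r_0'}\Psi$ is measurable with respect to this smaller factor. The other two slots are treated in the same way. \qed

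\section{Ruling out exact relations}\label{S:noexact}

\begin{proposition}\label{P:noexact}
If $d\notin\{0,1\}$, there are no $(X,\CL)$, $k$, and $\CA$ as in the conclusion of Theorem~\ref{T:exact}.
\end{proposition}

\begin{proof}
Suppose that they exist. We write
\[
x_\pm:=x\pm kh,\quad y_\pm:=y\pm kh,\quad W(x,y):=(x+y)^a(x-y)^b,\quad [\gamma]:=T_\gamma\CA.
\]
Let $(x',y')$ be one of the points $(x_\pm,y)$, $(x,y_\pm)$. Applying $T_{\gamma x'^d}$ to the relations of Theorem~\ref{T:exact}, we find that for every $\gamma\colon\Omega\to G$,
\begin{equation}\label{E:rule}
\text{each of }\ [\gamma x'^d],\ \ [\gamma x'^{d-1}y'],\ \ [\gamma W(x',y')]\ \text{ lies in the join of the other two.}
\end{equation}
We also have the identity
\begin{equation}\label{E:cross}
\zeta:=W(x_+,y)\,W(x_-,y)=W(x,y_+)\,W(x,y_-),
\end{equation}
since both sides equal $\big((x+y)^2-k^2h^2\big)^a\big((x-y)^2-k^2h^2\big)^b$.

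Let $\Gamma$ be the group of maps generated by $\lambda y+jh$, where $\lambda\in G$ and $j\in\Z$. Let $\delta_\lambda$ be the automorphism induced by $y\mapsto\lambda y$. For an interval $J\subset\Z$ put
\[
\CC:=\bigvee_{\gamma\in\Gamma,\ \lambda\in G}T_\gamma\delta_\lambda\CA,\qquad \Pi_J:=\overline{\bigvee_{j\in J}T_x^j\CC},
\]
where the hull is taken in $X^*$. The factors $\Pi_J$ contain $\CL^*$, and they are preserved by all $\delta_\lambda$ and by all $T_\gamma$ with $\gamma\in\Gamma$.

\smallskip
\textbf{Step 1} (Expanding in two ways). Applying \eqref{E:rule} at the points $(x,y_\pm)$ to the right side of \eqref{E:cross}, we get
\[
[\zeta]\subset[x^{2d}]\vee[x^{2d-1}y_+]\vee[x^{2d-1}y_-]\vee[x^{2d-2}y_+y_-]\subset\Pi:=\Pi_{[2d-2,2d]}.
\]
Now put $w:=x_+x_-$ and $W_-:=W(x_-,y)$. Applying \eqref{E:rule} at the points $(x_\pm,y)$, we get
\begin{align*}
[w^d]&\subset[x_+^dW_-]\vee[yx_+^dx_-^{d-1}],\\
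[x_+^dW_-]&\subset[\zeta]\vee[yx_+^{d-1}W_-],\\
[yx_+^{d-1}W_-]&\subset[yx_+^{d-1}x_-^d]\vee[y^2w^{d-1}].
\end{align*}
Let $\CW$ be generated by the factors $T_\gamma\CX$, where $\gamma$ is a monomial in $x_+,x_-$. Since $\CA\subset\CL^*\vee\CX$, we have shown that
\[
[w^d]\subset\Pi\vee T_y\CW\vee T_y^2\CW.
\]
The same argument, with the roles of $x'^d$ and $x'^{d-1}y'$ exchanged, gives
\[
[y^2w^{d-1}]\subset\Pi\vee T_y\CW\vee\CW.
\]

\smallskip
\textbf{Step 2} (Comparing coefficients in $y$). By Lemma~\ref{L:powers}, the factors $\CW$, $T_y\CW$, $T_y^2\CW$ are independent over $\Pi$. Since also $[w^d]\subset\Pi\vee\CW$ and $[y^2w^{d-1}]\subset\Pi\vee T_y^2\CW$, Step~1 implies that
\[
[w^d]\subset\Pi,\qquad[w^{d-1}]\subset\Pi.
\]
The automorphisms $T_\gamma\delta_\lambda$, $\gamma\in\Gamma$, commute with $T_w$ and preserve $\Pi$. So these inclusions remain true with $\CC$ in place of $\CA$. With $\rho:=w/x^2=1-k^2h^2/x^2$, they become
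\begin{equation}\label{E:degrees}
T_\rho^d\,\CC\subset\Pi_{[-2,0]},\qquad T_\rho^{d-1}\CC\subset\Pi_{[0,2]}.
\end{equation}

\smallskip
\textbf{Step 3} (Comparing degrees in $x$). Let $\Pi_-:=\Pi_{(-\infty,0]}$ and $\Pi_+:=\Pi_{[0,\infty)}$. By \eqref{E:degrees}, $T_\rho^d$ maps $\Pi_-$ into itself and $T_\rho^{d-1}$ maps $\Pi_+$ into itself. Since $d\notin\{0,1\}$, the integers $d$ and $d-1$ are nonzero and have the same sign. So $s:=d\,|d-1|=(d-1)\,|d|$ is a positive multiple of both, and
\[
T_\rho^s\CA\subset\Pi_-\cap\Pi_+.
\]
Let $\CW':=\bigvee_{\gamma\in\Gamma}T_\gamma\CX$ and $\CV:=\overline{\CL^*}\vee\CW'$, so that $\CC\subset\CV$. By Lemma~\ref{L:powers} with $v=x$, the factors $T_x^j\CW'$ are independent over $\overline{\CL^*}$. Hence $\bigvee_{j\le0}T_x^j\CV$ and $\bigvee_{j\ge0}T_x^j\CV$ are independent over $\CV$. Lemma~\ref{L:hull}(ii) now gives
\begin{equation}\label{E:const}
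T_\rho^s\CA\subset\overline\CV=\overline{\CL^*\vee\CW'}.
\end{equation}

\smallskip
\textbf{Step 4} (The contradiction). Let $F\in L^\infty(X)$ with $F\perp\CL$, and let $\Psi$ be a field that does not depend on $x$. Computing on $X\times_\CL X$ and using Lemma~\ref{L:pair}(iv), we get
\[
\norm{\E(T_\rho^sF\cdot\Psi|\CL^*)}^2=\E_\Omega\langle T_\rho^s(F\otimes F),\Psi_{y,h}\otimes\Psi_{y,h}\rangle=0.
\]
Such fields generate a factor containing $\CW'$. So $T_\rho^s\CX^\circ\perp_{\CL^*}(\CL^*\vee\CW')$. By Lemma~\ref{L:pairwise}, $\CL^*$ is closed in $T_\rho^s\CX^\circ$, and Lemma~\ref{L:hull}(i) gives $T_\rho^s\CX^\circ\perp_{\CL^*}\overline\CV$. Together with \eqref{E:const}, this forces $\CA=\CL^*$, a contradiction.
\end{proof}

Combining Lemma~\ref{L:pairwise}, Theorem~\ref{T:exact}, and Proposition~\ref{P:noexact}, we get the following.

\begin{corollary}\label{C:indep}
Let $d\notin\{0,1\}$ and let $(X,\CL)$ be a closed pair. Then $\CX$, $T_t\CX$, and $T_{R(t)}\CX$ are jointly independent over $\CL^*$.
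\end{corollary}

\section{Proofs of the main results}\label{S:proofs}

\subsection{The smallest closed factor}
Let $\mathcal N$ be the trivial factor, $\CK:=\mathcal N^+$, and $\CD:=\overline{\mathcal N}$.

\begin{proposition}\label{P:distal}
If $X$ is ergodic, then $T_t\CD$ is independent of $\CV:=\CX\vee T_{R(t)}\CX$ in $X^*$.
\end{proposition}

\begin{proof}
\textbf{Step 1} (The factor $\CK$). We show that for bounded $F_0,F_2$ and $F_1\in L^2(\CK)$,
\begin{equation}\label{E:formula}
I:=\E_\Omega\int F_0\cdot T_tF_1\cdot T_{R(t)}F_2\,d\mu=\int F_1\,d\mu\int F_0\cdot\E(F_2|\CZ_q)\,d\mu.
\end{equation}
By Lemma~\ref{L:pair}, this says that $T_t\CK$ is independent of $\CV$.

If the spectral measure of $F\in L^2(X)$ gives no mass to any coset of $\CM_*$, then $\M_\lambda|\langle T_\lambda F,F\rangle|^2=0$. The computation \eqref{E:tensor}, which over $\mathcal N$ is valid for $F\in L^2(X)$, then gives $F\perp\CK$. So it suffices to prove \eqref{E:formula} for complex valued $F_1\in L^2(X)$ whose spectral measure is supported on a single coset $f\CM_*$.

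If $F_2$ is $\CZ_q$-measurable, \eqref{E:formula} follows from parts (i) and (ii) of Lemma~\ref{L:pair}. Suppose that $F_2\perp\CZ_q$. We argue as in the Daboussi--K\'atai criterion \cite{Ka86}. By \eqref{E:M}, for every $\varepsilon>0$ and $J\in\N$ there are distinct $\lambda_1,\dots,\lambda_J\in G$ with $\norm{T_{\lambda_j}F_1-f(\lambda_j)F_1}<\varepsilon$. Invariance under $t\mapsto\lambda_jt$ gives
\[
I=\E_\Omega\int F_0\cdot T_tF_1\cdot\E_{j\in[J]}f(\lambda_j)T_{R(\lambda_jt)}F_2\,d\mu+O(\varepsilon).
\]
By Lemma~\ref{L:pair}(iii), the functions $T_{R(\lambda_jt)}F_2$ are pairwise orthogonal in $L^2(X^*)$. Hence $I=O(J^{-1/2}+\varepsilon)$, and so $I=0$.

\smallskip
\textbf{Step 2} (Induction). Independence of $\CV$ is preserved by increasing joins. So it suffices to show that if $\CU\subset\CX$ is a factor such that $T_t\CU$ is independent of $\CV$, then so is $T_t(\CU^+)$.

Let $\Psi\in L^\infty(\CV)$, and write $\Psi=\Psi'+\Psi''$ with $\Psi':=\E(\Psi|\mathcal N^+_\CV)$. The function $\Psi''$ is mixing over $\mathcal N$. By independence it is mixing over $T_t\CU$, so $\Psi''\perp T_t(\CU^+)$ by Lemma~\ref{L:plus}. The same lemma shows that $\E(\Psi'|T_t\CX)$ is $T_t\CK$-measurable, so it is constant by Step~1. Therefore $\E(\Psi|T_t(\CU^+))$ is constant.
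\end{proof}

\subsection{Proof of Theorem~\ref{T:limit}}
By Corollary~\ref{C:indep} with $\CL=\CD$, the left side of \eqref{E:formula} does not change when $F_1$ is replaced by $\E(F_1|\CD)$. Proposition~\ref{P:distal} and Lemma~\ref{L:pair} then give \eqref{E:formula} for all bounded $F_0,F_1,F_2$. The law of $t$ does not depend on $K'$, and the ultrafilters $\mathfrak u$ and $\mathfrak v_K$ were arbitrary. The theorem follows. \qed

\subsection{Proof of Theorem~\ref{T:rec}}
Let $\mu=\int\mu_\iota\,d\iota$ be the ergodic decomposition. Apply Theorem~\ref{T:limit} to $\mu_\iota$ with $F_0=F_2=\mathbf 1_A$ and $F_1=T_{1/c}\mathbf 1_A$. The limit is
\[
\mu_\iota(A)\int\E(\mathbf 1_A|\CZ_q)^2\,d\mu_\iota\ge\mu_\iota(A)^3.
\]
By Fatou's lemma and Jensen's inequality,
\[
\liminf_{K\to\infty}\liminf_{N\to\infty}\E_{K,N}\,\mu\big(A\cap T_{t/c}^{-1}A\cap T_{R(t)}^{-1}A\big)\ge\mu(A)^3.
\]
Each finite set of values of $t$, as well as the set $t\ge1$, contributes nothing in the limit. This proves the theorem. \qed

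\subsection{Proof of Theorem~\ref{T:density}}
Let $E\subset\N$ have positive multiplicative density. By the correspondence principle \cite{Be05}, there are a multiplicative action and a set $A$ with $\mu(A)>0$ such that, for all $\lambda,\lambda'\in G$, the inequality $\mu(A\cap T_\lambda^{-1}A\cap T_{\lambda'}^{-1}A)>0$ implies that $x,\lambda x,\lambda'x\in E$ for some $x$. The numbers $1$, $t/c$, $R(t)$ are distinct for all but finitely many $t$. By Theorem~\ref{T:rec}, we can therefore find $t\in(0,1)$ and $x$ such that $x$, $y:=xt/c$, and $z:=xR(t)$ are distinct elements of $E$. They satisfy $x^{d-1}z=(x+cy)^a(x-cy)^b$. \qed

\section{Further directions}

\subsection{Other curves}
The arguments of Sections~\ref{S:closed}, \ref{S:exact}, and \ref{S:proofs} use the function $R$ only through Lemma~\ref{L:pair} and Corollary~\ref{C:indep}. Its precise shape enters in \eqref{E:cross}, which requires the finite zeros and poles of $R$ to lie among two opposite numbers. In particular, we do not cover all the quadratic equations considered in \cite[Section~2.3]{F25}.

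\begin{problem}
Let $R$ be a rational function with rational zeros and poles, with $R(0)=1$, which is not a polynomial of degree at most one. Does every set of positive multiplicative density contain $x,y,xR(y/x)$?
\end{problem}

\subsection{Ces\`aro averages}
Our averages are invariant under dilations of $t$, and this is essential in Lemmas~\ref{L:powers} and \ref{L:tight}. Problem~3 of \cite{F25}, which was proposed as a route to \eqref{E:modelrec}, asks for a characteristic factor for the unweighted averages over $m,n\in[N]$. We have not settled it in that form.

\begin{problem}
For an arbitrary multiplicative action and $\mu(A)>0$, does the set of pairs $(m,n)$ satisfying \eqref{E:modelrec} have positive lower density?
\end{problem}

\end{document}
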